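\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\HH}{{\operatorname{H}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
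\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Random generalized Fermat and superelliptic equations]{The local-global principle for random generalized Fermat and superelliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\gcd(p,q)\ge 3$, then $100\%$ of the everywhere locally soluble equations $Ax^p+By^q=Cz^r$ have no solution in coprime integers. We prove the same for the equations $cz^m=F(x,y)$ whenever the associated stacky curves have genus greater than~$1$. Both results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $p,q,r\ge 2$, and let $A,B,C$ be nonzero integers. A solution of
\begin{equation}\label{E:fermat}
Ax^p+By^q=Cz^r
\end{equation}
in a ring is \defi{primitive} if $x,y,z$ generate the unit ideal. Removing the origin from \eqref{E:fermat} and dividing by the weighted action of $\mathbb{G}_m$ gives a stacky curve over $\Z$. It has a point over a principal ideal domain exactly when \eqref{E:fermat} has a primitive solution there. Call an equation \defi{soluble} if it has a primitive solution in $\Z$, and \defi{locally soluble} if it has one in $\R$ and in every $\Z_\ell$.

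Bhargava and Poonen \cite{BP} found the genus at which the local-global principle for integral points on stacky curves begins to fail: it holds in genus less than $1/2$, and it can fail in genus $1/2$. Santens \cite{Santens} showed that descent accounts for all failures in genus less than $1$. Counterexamples of the form \eqref{E:fermat} have long been known; see \cite[Section~8]{DG} and \cite{Kraus}. This leaves the question: Are the counterexamples the exception or the rule?

Our first theorem shows that they are the rule as soon as two of the exponents have a common divisor greater than $2$, whatever the third exponent may be.

\begin{theorem}\label{T:fermat}
Let $p,q,r\ge 2$, and suppose that $d:=\gcd(p,q)\ge 3$. Among the locally soluble equations \eqref{E:fermat} with $0<|A|,|B|,|C|\le H$, the proportion that are soluble is $O\bigl((\log H)^{-1/(3d)}\bigr)$. In particular, $100\%$ of them violate the local-global principle.
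\end{theorem}

\begin{remark}
For $p=q=r\ge 6$, Dietmann and Marmon \cite{DM} deduced the last assertion from the $abc$ conjecture. The locally soluble equations are counted in \cite{KPSS} when $p=q=r$, and studied in \cite{KK} for general exponents. Theorem~\ref{T:fermat} covers, for instance, all signatures $(n,n,m)$ with $n\ge3$. It includes $(3,3,2)$, where the genus is less than $1$.
\end{remark}

\begin{remark}
The bound $d\ge3$ cannot be lowered: the local-global principle always holds in signature $(2,2,2)$. It also holds for a positive proportion of the locally soluble equations $x^2+By^2=Cz^3$ \cite{DKKRSW}. We prove nothing about signatures, such as $(2,3,7)$, in which no two exponents have a common divisor greater than $2$.
\end{remark}

Our second theorem concerns the other family studied by Darmon and Granville \cite{DG}. Let $F=a_0x^n+\cdots+a_ny^n$ be an integral binary form, let $c$ be a nonzero integer, and consider
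\begin{equation}\label{E:super}
cz^m=F(x,y).
\end{equation}
If $\disc F\ne0$, the associated stacky curve has genus greater than $1$ if and only if $n(1-1/m)>2$.

\begin{theorem}\label{T:super}
Suppose that $n(1-1/m)>2$. Among the locally soluble equations \eqref{E:super} with $|c|,|a_0|,\dots,|a_n|\le H$, the proportion that are soluble is $O\bigl((\log H)^{-1/7}\bigr)$.
\end{theorem}

\begin{remark}
For $m=2$ and $c=1$, Bhargava \cite{Bhargava13} and Swaminathan \cite{Swaminathan} proved that most equations \eqref{E:super} are insoluble when $n$ is large. Theorem~\ref{T:super} reaches $100\%$ for each fixed $n$ and $m$, but it needs $c$ to vary. For results on twists of a fixed curve under the $abc$ conjecture, see \cite{KL}.
\end{remark}

As in \cite{DG}, we specialize a Galois cover of $\PP^1$ at a solution. This gives a solution of an embedding problem whose behavior at the primes dividing the coefficients is severely restricted. The main new ingredient is Proposition~\ref{P:main}. It bounds the probability that an embedding problem with nilpotent kernel has such a solution by essentially the product of local masses that the Malle--Bhargava heuristics \cite{Bhargava07} predict. The bound holds for every nilpotency class. It also requires no information about class groups, which matters because the field $\Q(\sqrt[d]{-A/B})$ varies with the equation.

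The idea of comparing Galois cohomology classes at the vertices of a cube of primes is due to Smith \cite{Smith}. The groups that arise from our repeated use of the Cauchy--Schwarz inequality are versions of the cube groups of Host and Kra \cite{HK}. For another approach to counting nilpotent extensions, see \cite{KP}.

\section{Good sets of primes}\label{S:good}

Write $\GG=\Gal(\Qbar/\Q)$. For each prime $\ell$, fix an embedding $\Qbar\to\Qbar_\ell$. In the resulting decomposition group $\GG_\ell$, fix a Frobenius element $\phi_\ell$ and an element $\iota_\ell$ of the inertia group that generates its tame quotient. All homomorphisms are continuous. For a finite set $S$ of primes, let $[S]$ be their product.

Fix a small $\eps>0$, and put
\[
L=\log H,\qquad P_0=\exp(L^\eps).
\]
A prime is \defi{large} if it exceeds $P_0$. A \defi{block} is the set of primes in an interval $(P,2P]$ with $P_0\le P\le H$.

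The proofs choose, in this order, the number $\eps$, some finite groups, and constants $\kappa$, $k$, $D$. Then $H\to\infty$. Implied constants may depend on these choices and on $p,q,r,m,n$, but on nothing else. The constant in an exponent $L^{O(\eps)}$ depends only on $p,q,r,m,n$, and the one in $L^{O(1)}$ does not depend on $D$. The constants are not effective.

Extend a bounded function $g\ge0$ on the primes to nonzero integers by $g(j)=\prod_{\ell\mid j}g(\ell)$. We use the standard estimates
\begin{equation}\label{E:mean}
\sum_{1\le j\le x}g(j)\ll\frac{x}{\log x}\exp\sum_{\ell\le x}\frac{g(\ell)}{\ell},
\qquad
\sum_{\substack{1\le j\le x\\ j\text{ squarefree}}}\frac{g(j)}{j}\gg\exp\sum_{\ell\le x}\frac{g(\ell)}{\ell}.
\end{equation}
The constants depend only on a bound for $g$. For the first, see \cite[Chapter~III.3]{Tenenbaum}. For the second, expand the Euler product over the primes below a small power of $x$ and apply Markov's inequality to $\log j$. We also use that only $O(H\exp(-L^{1-\eps}/2))$ positive integers up to $H$ have no large prime factor \cite[Chapter~III.5]{Tenenbaum}.

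Our analytic input is a theorem of Lemke Oliver and Smith \cite[Definition~1.8 and Theorem~1.9]{LS}. For $0<\eta<1$, a nontrivial Galois extension $K/\Q$ is \defi{$\eta$-bad} if some faithful irreducible character $\chi$ of $\Gal(K/\Q)$ satisfies
\[
\Bigl|\sum_{\ell\le x\text{ unramified}}\chi(\phi_\ell)\Bigr|\ge\frac{x}{\log x}\,e^{-c_\eta\sqrt{\log x}}
\quad\text{for some }x\ge(\log|\disc K|)^{2+[K:\Q]/(2\eta)},
\]
where $c_\eta=\min\bigl(\eta^{1/2}/18,\,[K:\Q]^{-1/2}/29\bigr)$. The theorem says that at most $x^{\eta+o(1)}$ such fields have degree at most $D$ and $|\disc K|\le x$.

Take $\eta=1/(10D^2)$. For each $\eta$-bad field of degree at most $D$, form the product $b$ of its ramified primes, and let $\calB$ be the set of these products. Since $|\disc K|\ll b^D$, the set $\calB$ has $O(x^{1/(8D)})$ elements up to $x$. Define
\[
\beta(S)=\sum_{\substack{b\in\calB\\ L^{20D^2}<b\le H^D}}\Bigl(\frac{\gcd(b,[S])}{b}\Bigr)^{1/2}.
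\]
Each $b$ in the sum has $O(L)$ prime factors. So for every $S$ and every block $X\subset(P,2P]$,
\begin{equation}\label{E:beta}
\frac1{\#X}\sum_{\ell\in X}\beta(S\cup\{\ell\})\le\Bigl(1+O\Bigl(\frac{LP^{1/2}}{\#X}\Bigr)\Bigr)\beta(S)\le2\beta(S).
\end{equation}
Call $S$ \defi{good} if $\#S\le\kappa\log L$, $[S]\le H^\kappa$, and $\beta(S)\le L^{-D}$. A subset of a good set is good.

\begin{lemma}\label{L:chebotarev}
Suppose that $[S]\le H^D$ and $\beta(S)<1$. Let $K/\Q$ be Galois of degree at most $D$ and unramified outside $S$. Let $f$ be a bounded class function on $\Gal(K/\Q)$ with mean $\bar f$. Then
\[
\sum_{\ell\le x,\ \ell\notin S}f(\phi_\ell)=\bigl(\bar f+O(L^{-D})\bigr)\pi(x)\qquad\text{for all }x\ge P_0.
\]
\end{lemma}

\begin{proof}
The $O(L)$ primes in $S$ are negligible. By linearity we may assume that $f$ is a nontrivial irreducible character, and after shrinking $K$, that it is faithful. We have $\log|\disc K|\ll L$, so the result follows from the definition if $K$ is not $\eta$-bad.

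If $K$ is $\eta$-bad, then $\beta(S)<1$ forces the product of its ramified primes to be at most $L^{20D^2}$. Thus $|\disc K|$ is at most a fixed power of $\log x$. In this range the effective Chebotarev theorem \cite{LO} has error term $O(x^{\beta_0}+xe^{-c\sqrt{\log x}})$, where $c>0$ and $\beta_0$ is the possible exceptional zero of $\zeta_K$. By the theorems of Stark \cite{Stark} and Siegel, $1-\beta_0\gg_\theta|\disc K|^{-\theta}$ for every $\theta>0$. This suffices.
\end{proof}

\begin{lemma}\label{L:typical}
Let $R\in\Z[x_1,\dots,x_s]$ be nonzero, with no repeated nonconstant factor. If $\kappa$ and $D$ are large in terms of $R$, then all but $O(H^sL^{-10})$ integer points $a\in[-H,H]^s$ have the following properties:
\begin{enumerate}[\upshape(a)]
\item $R(a)\ne0$, and the set of primes dividing $R(a)$ is good;
\item at most $\log L/\sqrt{\log\log L}$ primes $\ell$ satisfy $\ell^2\mid R(a)$.
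\end{enumerate}
\end{lemma}

We call such points \defi{typical} for $R$.

\begin{proof}
Choose $a$ at random. We may ignore the event $R(a)=0$. For $i\in\{1,2\}$, a proportion $O(\ell^{-i})$ of the points modulo $\ell^i$ are zeros of $R$, because the singular locus of $R=0$ has codimension at least $2$ in affine space. So if $j$ is a product of $u$ distinct primes and $j^i\le H$, then $j^i\mid R(a)$ with probability $O(C^uj^{-i})$, where $C$ depends only on $R$.

If $u_0$ primes satisfy $\ell^i\mid R(a)$, then the product $j$ of the smallest $u=\lfloor u_0/(1+\deg R)\rfloor$ of them has $j^i\le H$. For $i=1$ and $u_0=\lceil\kappa\log L\rceil$, this event therefore has probability $\ll(C\sum_{\ell\le H}1/\ell)^u/u!$, which is $O(L^{-10})$ if $\kappa$ is large. For $i=2$ and $u_0=\lceil\log L/\sqrt{\log\log L}\rceil$, we have $j\ge u!\ge L^{20}$. The probability is then $\ll\sum_{j\ge L^{20}}j^{-3/2}\ll L^{-10}$.

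It remains to bound $\beta$. A squarefree $j>H$ has either a divisor in $[H^{1/2},H]$ or a prime factor greater than $H$. Such a prime divides $R(a)$ with probability $O(1/H)$. Hence every squarefree $j\le H^D$ divides $R(a)$ with probability $O(j^{-1/(3D)})$. The mean of $(\gcd(b,R(a))/b)^{1/2}$ is thus
\[
\ll\sum_{j\mid b}(j/b)^{1/2}j^{-1/(3D)}\ll b^{-1/(4D)}.
\]
Summing over $b\in\calB$ with $L^{20D^2}<b\le H^D$ shows that $\beta$ has mean $O(L^{-2D})$. Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{L:blocks}
Let $g\ge\eps$ be a bounded function on the primes. Let $\calC$ be a set of nonzero integers in $[-H,H]$, each having $O(\log L)$ distinct prime factors, at least $k$ of them large. Suppose that for every nonzero $c_0$ and all blocks $X_1,\dots,X_k$, the proportion of $(\ell_i)\in\prod X_i$ with $c_0\ell_1\cdots\ell_k\in\calC$ is at most $Wg(c_0)$. Then
\[
\#\calC\le WHL^{-1+o(1)}\exp\sum_{\ell\le H}g(\ell)/\ell .
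\]
\end{lemma}

\begin{proof}
Use only the blocks with $P=2^jP_0$. Then $\#\calC\le W\sum g(c_0)\prod\#X_i$, summed over those $(c_0,X_1,\dots,X_k)$ that produce an element of $\calC$. For $(\ell_i)\in\prod X_i$, the integer $c=c_0\ell_1\cdots\ell_k$ satisfies $|c|\le2^kH$ and $g(c_0)\le\eps^{-k}g(c)$. Each $c$ arises $O((\log L)^k)$ times. Apply \eqref{E:mean}.
\end{proof}

\begin{lemma}\label{L:roots}
Let $S$ be good. Let $f\in\Z[T]$ be irreducible over $\Q$ and of bounded degree, with leading coefficient and discriminant divisible only by primes in $S$. For $\ell\notin S$, let $\nu(\ell)$ be the number of roots of $f$ in $\F_\ell$; for $\ell\in S$, put $\nu(\ell)=0$. Let $\calP=\{\ell:\nu(\ell)>0\}$. Let $\delta$ be the proportion of elements of the Galois group of $f$ that fix a root. If $D$ is large, the following hold.
\begin{enumerate}[\upshape(a)]
\item We have $\sum_{\ell\le H}\nu(\ell)/\ell\le(1+\eps\deg f)\log L+O(1)$.
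\item Let $U$ be a quotient of $\prod_{\ell\in S}\Z_\ell^\times$ of bounded exponent, and let $u$ be a product of primes in $\calP$. Then $\gg HL^{\delta-1-\eps}/\#U$ positive integers up to $H$ are products of primes in $\calP$ and have the same image as $u$ in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{L:chebotarev} and partial summation over the large primes give (a). They also show that the sum of $1/\ell$ over the $\ell\in\calP$ up to $H^{1/3}$ is at least $(\delta-\eps)\log L-O(1)$.

Let $c_0\le H^{1/3}$ be a product of primes in $\calP$. View a character $\chi$ of $U$ as a Dirichlet character, and hence as a character of $\GG$. By Frobenius reciprocity, the mean of $\nu\chi$ is $1$ if $\chi$ is trivial on the stabilizer of a root, and $0$ otherwise. In the first case $\chi=1$ on $\calP$, so $\chi(c_0/u)=1$.

Let $X$ be the block in $(H/(2c_0),H/c_0]$. By orthogonality and Lemma~\ref{L:chebotarev}, the sum of $\nu(\ell)$ over the $\ell\in X$ with $c_0\ell=u$ in $U$ is at least $(1/\#U-O(L^{-D}))\#X$. Since $\#U\le L^{O(1)}$, there are $\gg H/(c_0L\,\#U)$ such $\ell\in\calP$. Sum over $c_0$ using \eqref{E:mean}.
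\end{proof}

\section{Embedding problems with nilpotent kernel}\label{S:nilpotent}

Let $E$ be a finite group with a nilpotent normal subgroup $N$. A \defi{normal generator} is an element whose $E$-conjugates generate $N$. A \defi{lift} of a homomorphism to $E/N$ is a homomorphism to $E$ that induces it.

\begin{proposition}\label{P:main}
Given $E,N,\kappa,\eps$, the following holds for all large $k$, and for all $D$ large in terms of $k$. Let $S$ be a good set containing the primes that divide $\#E$. Let $\rho\colon\GG\to E/N$ be surjective and unramified outside $S$. For $v\in S$, let $\Lambda_v$ be a set of lifts of $\rho|_{\GG_v}$ that is stable under conjugation by $N$. Let $X_1,\dots,X_k$ be blocks. Let $Z\subseteq\prod X_i$ be the set of tuples of distinct primes $\ell_i\notin S$ for which $\rho$ has a lift $\xi$ such that
\begin{enumerate}[\upshape(a)]
\item $\xi$ is unramified outside $S\cup\{\ell_1,\dots,\ell_k\}$;
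\item $\xi|_{\GG_v}\in\Lambda_v$ for every $v\in S$;
\item $\xi(\iota_{\ell_i})$ is a normal generator for every $i$.
\end{enumerate}
Then
\[
\frac{\#Z}{\prod\#X_i}\ll L^\eps\prod_{v\in S}\frac{\#\Lambda_v}{\#N}.
\]
\end{proposition}

We begin with a statement about abelian kernels. Let $V$ be a finite $\GG$-module generated by one element $t$. Let $S\subseteq\Sigma$ be finite sets of primes such that $S$ contains those dividing $\#V$, and $V$ is unramified outside $\Sigma$. For distinct primes $\ell,\ell'\notin\Sigma$, a \defi{label} of $(\ell,\ell')$ consists of a cocycle $\gamma\colon\GG\to V$ and elements $u_v\in V$ for $v\in S$, such that
\begin{itemize}
\item $\gamma$ vanishes on the inertia groups outside $\Sigma\cup\{\ell,\ell'\}$;
\item $\gamma(\iota_\ell)=-t$ and $\gamma(\iota_{\ell'})=t$;
\item $\gamma(\sigma)=\sigma u_v-u_v$ for all $v\in S$ and $\sigma\in\GG_v$.
\end{itemize}

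\begin{lemma}\label{L:labels}
Suppose that $\#V$ and $\#(\Sigma-S)$ are bounded, that $D$ is large in terms of $\#V$, that $[\Sigma]\le H^D$, and that $\beta(\Sigma)<1$. Then there is a number $Q\ge1$ such that
\begin{enumerate}[\upshape(a)]
\item every pair has $O(Q)$ labels;
\item for every block $X$, the proportion of pairs in $X^2$ having a label is $O(Q^{-1}+L^{-D})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the group of roots of unity of order dividing $\#V$, and let $V^*=\Hom(V,\mu)$. Define $\Sel\subseteq\HH^1(\Q,V)$ by local conditions $\mathcal L_v$: zero for $v\in S$, all of $\HH^1(\Q_v,V)$ for $v\in\Sigma-S$ and $v=\infty$, and the unramified subgroup elsewhere. Define $\Sel^*\subseteq\HH^1(\Q,V^*)$ by the dual conditions. Put $Q=\#\Sel^*$.

(a) The cocycles of two labels differ by a cocycle whose class is in $\Sel$. So there are at most $\#V\cdot\#\Sel\cdot\prod_{v\in S}\#V^{\GG_v}$ labels. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} gives
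\[
\frac{\#\Sel}{\#\Sel^*}=\frac{\#\HH^0(\Q,V)}{\#\HH^0(\Q,V^*)}\prod_v\frac{\#\mathcal L_v}{\#\HH^0(\Q_v,V)}\ll\prod_{v\in S}\frac1{\#V^{\GG_v}}.
\]

(b) Let $\GG_t\le\GG$ be the subgroup of elements that multiply $t$ by the value of the cyclotomic character. It has bounded index, since it contains the kernel $\GG_0$ of the action on $V\oplus\mu$. For $\sigma\in\GG_t$ and $y\in V^*$, we have $(\sigma y)(t)=y(t)$. Hence each $\chi\in\Sel^*$ defines a homomorphism
\[
\chi_t\colon\GG_t\to\mu,\qquad\sigma\mapsto\chi(\sigma)(t),
\]
independent of the cocycle representing $\chi$. If $\chi_t=1$, then $\chi(\GG_0)$ is a submodule of $V^*$ that kills the generator $t$, so it is zero. Then $\chi$ is inflated from $\GG/\GG_0$. Thus $\chi_t=1$ for only $O(1)$ classes $\chi$.

Suppose that $(\ell,\ell')$ has a label with cocycle $\gamma$. The restriction of $\gamma$ to inertia at $\ell$ is Frobenius-equivariant, so $\phi_\ell t=\ell t$. That is, $\phi_\ell\in\GG_t$, and likewise $\phi_{\ell'}\in\GG_t$. For $\chi\in\Sel^*$, the local invariants of $\gamma\cup\chi$ vanish away from $\ell$ and $\ell'$. At $\ell$, where $\chi$ is unramified, the invariant corresponds to $\chi(\phi_\ell)(\gamma(\iota_\ell))$ under an embedding $\mu\to\Q/\Z$ depending only on $\iota_\ell$. The same holds at $\ell'$. The invariants sum to zero, so there is an $a\in(\Z/\#V\Z)^\times$ such that
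\[
\chi_t(\phi_{\ell'})=\chi_t(\phi_\ell)^a\qquad\text{for all }\chi\in\Sel^*.
\]

Fix $\ell$ and $a$, and let $\psi(\chi)$ denote the right side. View $\mu$ inside $\mathbb C^\times$. The class function $f=Q^{-1}\sum_\chi\overline{\psi(\chi)}\chi_t$ on $\GG_t$ takes only the values $0$ and $1$, and $f(\phi_{\ell'})=1$. Therefore the class function
\[
\Ind f=Q^{-1}\sum_{\chi\in\Sel^*}\overline{\psi(\chi)}\,\Ind\chi_t
\]
on $\GG$ is nonnegative, and it is at least $1$ at $\phi_{\ell'}$. Each $\Ind\chi_t$ factors through a Galois extension of bounded degree unramified outside $\Sigma$. Its mean is $1$ if $\chi_t=1$, and $0$ otherwise. Apply Lemma~\ref{L:chebotarev} to each term separately. This bounds the proportion of possible $\ell'\in X$ by $O(Q^{-1}+L^{-D})$.
\end{proof}

We have no useful upper bound for $Q$, which measures torsion in a class group. None will be needed, because $Q$ cancels between (a) and (b).

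Now fix the good set $S$. A \defi{system of length $j$} for $(E,N)$ consists of
\begin{itemize}
\item a finite set $\Sigma\supseteq S$ and a surjection $\rho\colon\GG\to E/N$ unramified outside $\Sigma$;
\item homomorphisms $\lambda_v\colon\GG_v\to E$ for $v\in S$, and normal generators $\tau_1,\dots,\tau_j$;
\item blocks $X_1,\dots,X_j$ and a set $Z\subseteq\prod X_i$ of tuples of distinct primes outside $\Sigma$;
\item for each $x=(\ell_i)\in Z$, a lift $\xi_x$ of $\rho$, unramified outside $\Sigma\cup\{\ell_1,\dots,\ell_j\}$, such that $\xi_x(\iota_{\ell_i})=\tau_i$ for all $i$ and $\xi_x|_{\GG_v}$ is $N$-conjugate to $\lambda_v$ for all $v\in S$.
\end{itemize}
A \defi{framing} of $\xi_x$ is a tuple $(h_v)\in N^S$ with $\xi_x|_{\GG_v}=h_v^{-1}\lambda_vh_v$. Every $\xi_x$ has exactly $\Phi:=\prod_{v\in S}\#Z_N(\lambda_v)$ framings, where $Z_N(\lambda_v)$ is the centralizer in $N$ of the image of $\lambda_v$. The \defi{weight} of the system is $\alpha=\Phi\,\#Z/\prod\#X_i$. Note that
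\begin{equation}\label{E:trivial}
\alpha\le\Phi\le(\#N)^{\#S}\le L^{\kappa\log\#N}.
\end{equation}
Define
\[
E'=\{(a,b)\in E^2:aN=bN\},\qquad N'=\{(a,b)\in N^2:a\equiv b\bmod[N,N]\}.
\]

\begin{lemma}\label{L:doubling}
Suppose that a system of length $j\ge1$ for $(E,N)$ has weight $\alpha\ge1$. Suppose also that $\#(\Sigma-S)$ is bounded, $[\Sigma]\le H^D$, and $\beta(\Sigma)<1$. If $D$ is large in terms of $E$ and $\kappa$, then there is a system of length $j-1$ for $(E',N')$ of weight $\gg\alpha^2$. Its set $\Sigma'$ is obtained by adding two primes of $X_1$ to $\Sigma$, and $\beta(\Sigma')\le16\Phi^2\beta(\Sigma)$.
\end{lemma}

\begin{proof}
Let $V=N/[N,N]$, with $\GG$ acting through $\rho$. Since $\rho$ is surjective, the image $t$ of $\tau_1$ generates $V$. Let $Y=X_2\times\cdots\times X_j$.

By Cauchy--Schwarz, the triples $(\ell,\ell',y)$ with $(\ell,y),(\ell',y)\in Z$ have density at least $\alpha^2/\Phi^2$ in $X_1^2\times Y$. Discard those with $\ell=\ell'$ or $\beta(\Sigma\cup\{\ell,\ell'\})>16\Phi^2\beta(\Sigma)$. By \eqref{E:beta} and Markov's inequality, they have density at most $1/\#X_1+1/(4\Phi^2)\le1/(2\Phi^2)$. The remaining triples have density at least $\alpha^2/(2\Phi^2)$.

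Consider a remaining triple, with framings $(h_v)$ of $\xi=\xi_{(\ell,y)}$ and $(h'_v)$ of $\xi'=\xi_{(\ell',y)}$. There are at least $\frac12\alpha^2(\#X_1)^2\#Y$ such framed triples. Each determines a label of $(\ell,\ell')$: take $\gamma(\sigma)$ and $u_v$ to be the images in $V$ of $\xi'(\sigma)\xi(\sigma)^{-1}$ and $h_v^{-1}h'_v$. The cocycle $\gamma$ is unramified at the primes of $y$ because $\xi$ and $\xi'$ agree on inertia there.

In particular, the proportion $\pi$ of pairs having a label is at least $1/(2\Phi^2)$. By \eqref{E:trivial}, the term $L^{-D}$ in Lemma~\ref{L:labels}(b) is negligible in comparison, so $\pi\ll1/Q$. By Lemma~\ref{L:labels}(a), the total number of labeled pairs is $O((\#X_1)^2)$. Hence some labeled pair $(\ell,\ell',\gamma,(u_v))$ comes from $\gg\alpha^2\#Y$ framed triples. Fix it, and let $Z'$ be the set of $y$ occurring in these triples.

We now build the new system, with $\Sigma'=\Sigma\cup\{\ell,\ell'\}$. The map $(a,b)\mapsto(ba^{-1},aN)$ identifies $E'/N'$ with $V\rtimes(E/N)$. For $y\in Z'$, the homomorphism $\Xi_y=(\xi_{(\ell,y)},\xi_{(\ell',y)})$ lifts $\rho'=(\gamma,\rho)$. This $\rho'$ is unramified outside $\Sigma'$. It is surjective because $\rho$ is surjective and $\rho'(\iota_{\ell'})=(t,1)$.

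For $i\ge2$, the element $(\tau_i,\tau_i)$ is a normal generator of $N'$. Indeed, its normal closure contains $(a,a)$ for all $a\in N$, and hence contains $[(a,a),(1,b)]=(1,[a,b])$ for all $a,b\in N$.

Finally, lift $u_v$ to $\tilde u_v\in N$ and put $\lambda'_v=(\lambda_v,\tilde u_v^{-1}\lambda_v\tilde u_v)$. Each of our framed triples gives a framing $(h_v,\tilde u_v^{-1}h'_v)_v\in(N')^S$ of $\Xi_y$. Distinct framed triples with the same $y$ give distinct framings. Thus the new weight is $\gg\alpha^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
Put $(E_0,N_0)=(E,N)$ and $(E_{i+1},N_{i+1})=(E_i',N_i')$. Write $C^1N=N\supseteq C^2N\supseteq\cdots$ for the lower central series. Induction on $j$ shows that
\[
C^jN'\subseteq\{(a,b)\in(C^jN)^2:a\equiv b\bmod C^{j+1}N\},
\]
so $\#C^jN'\le\#C^jN\cdot\#C^{j+1}N$. If $N$ has nilpotency class $h$, it follows that
\[
\log\#N_k\le\sum_{i<h}\binom ki\log\#C^{i+1}N\le(k+1)^h\log\#N.
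\]
Take $k$ so large that $\kappa\log\#N_k\le2^k\eps$.

We claim that every system of length $k$ with $\Sigma=S$ has weight $\alpha_0\ll L^\eps$. Let $\theta\in(0,1]$ be an admissible constant in the bound $\gg\alpha^2$ of Lemma~\ref{L:doubling}, for all $(E_i,N_i)$ with $i<k$ and all $\Sigma$ with $\#(\Sigma-S)\le2k$. We may assume that $\theta\alpha_0\ge1$. Apply that lemma $k$ times, obtaining weights with $\theta\alpha_i\ge(\theta\alpha_0)^{2^i}\ge1$. Its hypotheses persist if $D$ is large, since $[\Sigma]\le H^\kappa(2H)^{2k}$ and $\beta(\Sigma)\le L^{O(1)-D}$ at every stage. By \eqref{E:trivial}, $\alpha_k\le L^{2^k\eps}$. Hence $\theta\alpha_0\le L^\eps$, as claimed.

Choose a lift $\xi$ for each tuple in the set $Z$ of the proposition. Partition $Z$ according to the elements $\xi(\iota_{\ell_i})$ and the $N$-conjugacy classes of the $\xi|_{\GG_v}$. Each part defines a system, so it has density $\ll L^\eps/\Phi$. There are $O(1)$ choices for the elements, and the sum of $1/\Phi$ over the choices of conjugacy classes is $\prod_v(\#\Lambda_v/\#N)$.
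\end{proof}

\section{Covers of the line}\label{S:covers}

By a \defi{cover} we mean a finite Galois extension $\calK/\Q(T)$. Let $E$ be its group, $K\subset\Qbar$ its field of constants, and $G=\Gal(\calK/K(T))$. For a branch point $b$, let $I_b\le G$ be an inertia group, of order $e_b$. Define $w_b$ to be the number of elements of $Z_G(I_b)/I_b$ fixed by the normalizer of $I_b$ in $E$. If $Z_0\le G$ is central in $E$, then
\begin{equation}\label{E:w}
w_b\ge[Z_0:Z_0\cap I_b].
\end{equation}

Let $t\in\PP^1(\Q)$ be a point that is not a branch point. A $\Qbar$-valued place of $\calK$ above $t$ that is the identity on $K$ defines a \defi{specialization} $\xi_t\colon\GG\to E$. It lifts the natural map $\GG\to E/G$. Changing the place conjugates it by an element of $G$.

The cover has \defi{good reduction} at $\ell$ if $\ell\nmid\#E$, the closure of the branch locus in $\PP^1_{\Z_\ell}$ is \'etale over $\Z_\ell$, and the cover extends to an $E$-torsor over its complement. This holds for all but finitely many $\ell$. Write $i_b(t)$ for the intersection multiplicity of $t$ and $b$ at $\ell$. The description of $\xi_t$ in the next lemma is well known \cite{Beckmann,KLN}.

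\begin{lemma}\label{L:local}
Suppose that the cover has good reduction at $\ell$.
\begin{enumerate}[\upshape(a)]
\item If $e_b\mid i_b(t)$ for all branch points $b$, then $\xi_t$ is unramified at $\ell$.
\item Let $b\in\PP^1(\Q_\ell)$ be a branch point. There are a generator $\tau$ of a conjugate of $I_b$, and an element $\sigma\in E$ acting on $K$ as $\phi_\ell$, with the following properties. The set $J$ of all $G$-conjugates of the pairs $(\tau,\tau^a\sigma)$, $a\in\Z$, has at most $\#G/w_b$ elements. It contains $(\xi_t(\iota_\ell),\xi_t(\phi_\ell))$ whenever $i_b(t)\equiv1\pmod{e_b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t$ meets no branch point, then $\xi_t$ is unramified. Otherwise it meets a unique $b$, which lies in $\PP^1(\Q_\ell)$. Let $u$ be a parameter along the section $b$, and let $h=\#E$. By Abhyankar's lemma \cite[XIII.5]{SGA1}, the torsor over $\Z_\ell[[u]][1/u]$ is split by an unramified extension of $\Z_\ell$ together with $u^{1/h}$. So it is given by a homomorphism $\mu_h\rtimes\widehat\Z\to E$, which maps $\mu_h$ onto a conjugate $I$ of $I_b$. Let $\tau$ be the image of $\iota_\ell(\ell^{1/h})/\ell^{1/h}$, and let $\sigma$ be the image of Frobenius.

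Now specialize $u$ to an element of valuation $i_b(t)$. Up to $G$-conjugacy, we get $\xi_t(\iota_\ell)=\tau^{i_b(t)}$ and $\xi_t(\phi_\ell)\in I\sigma$. This proves everything but the bound on $\#J$.

Since $\sigma$ normalizes $I$, the set of $e_b$ pairs $(\tau,\tau^a\sigma)$ is stable under conjugation by a subgroup of $Z_G(I)$ of order $e_bw_b$. Hence $\#J\le e_b\cdot\#G/(e_bw_b)$.
\end{proof}

The next lemma produces covers for which all the $w_b$ are large.

\begin{lemma}\label{L:center}
Let $\calM/\Qbar(T)$ be a finite extension of genus $g\ge2$ that is Galois over $\Q(T)$. Let $s$ be a prime, and let $W\ge1$. Then there is a finite unramified $s$-extension $\calM'/\calM$, Galois over $\Q(T)$, such that at least $W$ elements of $\Gal(\calM'/\calM)$ are central in $\Gal(\calM'/\Q(T))$. Its degree is bounded in terms of $g$, $s$, and $W$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the maximal unramified pro-$s$ extension of $\calM$. Let $U=\Gal(\Omega/\calM)$, the pro-$s$ completion of a surface group. By Labute's theorem \cite{Labute}, the graded Lie algebra $\mathfrak g=\bigoplus_j(C^jU/C^{j+1}U)\otimes\F_s$ is the quotient of the free Lie algebra on $V=\mathfrak g_1\simeq\F_s^{2g}$ by one quadratic relation. So $\Gal(\Omega/\Q(T))$ acts on $\mathfrak g$ through its image $\Gamma\le\operatorname{GL}(V)$.

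Let $\mathfrak m=\mathfrak g'/\mathfrak g''$, where primes denote derived algebras. This is a graded module over $R=\Sym V$. The corresponding module for the free Lie algebra maps onto the submodule of $R\otimes V$ generated by the elements $a\otimes b-b\otimes a$, which has rank $2g-1$. The relation kills a cyclic submodule. So $\mathfrak m$ has rank at least $2g-2>0$.

The group $\Gamma$ acts faithfully on $\Frac R$. By Galois descent, $\mathfrak m\otimes_R\Frac R$ has a nonzero invariant element. Every nonzero element of $R$ divides a nonzero element of $R^\Gamma$. So we may multiply by invariants, first to clear denominators, and then to kill the torsion elements by which the $\Gamma$-conjugates differ. This gives an invariant element of $\mathfrak m$ that is not torsion. One of its homogeneous components has the same two properties. Since $R^\Gamma$ has Krull dimension $2g\ge2$, its graded pieces have unbounded dimension. Hence $\#\mathfrak m_j^\Gamma\ge W$ for some $j\ge2$.

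Write $\mathfrak m_j=C^jU/U_1$; the subgroup $U_1$ is characteristic in $U$. Choose a characteristic open subgroup $U_2\supseteq U_1$ such that the finite group $\mathfrak m_j$ injects into $U/U_2$. Let $\calM'$ be its fixed field. The choices depend only on $\Gamma$ and $W$, and there are finitely many possible $\Gamma$.
\end{proof}

\section{Locally soluble equations}\label{S:lower}

Keep the notation of Theorem~\ref{T:fermat}. Put $d_1=\gcd(q,r)$ and $d_2=\gcd(p,r)$, and let $g_i(\ell)=1/\gcd(d_i,\ell-1)$. Define
\[
\delta(e)=\frac1{\varphi(e)}\sum_{a\in(\Z/e\Z)^\times}\frac1{\gcd(e,a-1)},\qquad\Delta=\delta(d)+\delta(d_1)+\delta(d_2).
\]
Thus $\delta(d_i)$ is the mean of $g_i$ over the primes. Also, $\delta(d)$ is the proportion of invertible affine maps of $\Z/d\Z$ that have a fixed point. We have $\delta(e)\ge1/e$, and
\[
\delta(1)=1,\quad\delta(2)=\tfrac12,\quad\delta(3)=\tfrac23,\quad\delta(4)=\tfrac38,\quad\delta(6)=\tfrac13 .
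\]

\begin{proposition}\label{P:lower}
The number of locally soluble equations \eqref{E:fermat} with $0<A,B,C\le H$ is $\gg H^3L^{\Delta-3-\eps}$.
\end{proposition}

\begin{proof}
By the Weil bound and Hensel's lemma, there is a multiple $M$ of $(pqr)^3$ such that \eqref{E:fermat} has a solution in $\Z_\ell$ with $z=1$ whenever $\ell\nmid MABC$.

Consider the pairs $A=MA_0\ell_1$, $B=B_0\ell_2$ in $(H/2,H]$, where $A_0B_0\le H^{1/3}$ is squarefree and prime to $M$, and $\ell_1\ne\ell_2$ are primes. For each pair, put
\[
U=\prod_{\ell\mid A}\Z_\ell^\times/\Z_\ell^{\times d_1}\times\prod_{\ell\mid B}\Z_\ell^\times/\Z_\ell^{\times d_2}.
\]
Then $1/\#U\gg g_1(A_0)g_2(B_0)$. Applying \eqref{E:mean} to the function $\ell\mapsto g_1(\ell)+g_2(\ell)$ on the primes not dividing $M$ gives
\[
\sum_{A,B}1/\#U\gg H^2L^{\delta(d_1)+\delta(d_2)-2}.
\]
By Lemma~\ref{L:typical}, this remains true if we require the set $S$ of primes dividing $AB$ to be good.

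The polynomial $f=BT^d+A$ is Eisenstein at $\ell_1$, so it is irreducible over $\Q(\mu_d)$. Its Galois group is therefore the full affine group. The integer $u=f(1)=A+B$ is prime to $AB$, so it is a product of primes in the set $\calP$ of Lemma~\ref{L:roots}. That lemma provides $\gg HL^{\delta(d)-1-\eps}/\#U$ integers $C\le H$ that are products of primes in $\calP$ and equal $A+B$ in $U$.

These equations are locally soluble. If $\ell\mid A$, then $C/(A+B)$ and $1+A/B$ are $d_1$th powers in $\Z_\ell^\times$. So is $C/B$, and hence there is a solution with $x=0$ and $y,z$ units. The case $\ell\mid B$ is similar. If $\ell\mid C$, then $-A/B$ is a $d$th power in $\Z_\ell^\times$, so there is a solution with $z=0$ and $x,y$ units. Real solutions exist since $A,C>0$.
\end{proof}

\section{Proof of Theorem~\ref{T:fermat}: generalized Fermat equations}

\subsection*{Step 1: the cover}
Let $\vartheta^d=T$. We construct a cover $\calK\ni\vartheta$ with the following properties.
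\begin{itemize}
\item Its branch points are $0,\infty,1$, and $e_0\mid p$, $e_\infty\mid q$, $e_1\mid r$.
\item The group $N=\Gal(\calK/K(\vartheta))$ is nilpotent.
\item The number $\Theta=1/w_0+1/w_\infty+1/w_1$ satisfies $\Delta-\Theta\ge1/(2d)$.
\end{itemize}
These properties depend only on $\calK\Qbar$, so it suffices to specify that field. For $e\mid r$, put
\[
\calM_e=\Qbar\Bigl(\vartheta,\ \Bigl(\frac{\vartheta-\zeta}{\vartheta-1}\Bigr)^{1/e}:\zeta\in\mu_d\Bigr).
\]
It is Galois over $\Q(T)$, with ramification indices $d,d,e$ above $0,\infty,1$.

Suppose that $r$ has a prime power divisor $e=s^j$ with $d(1-1/e)>2$. Then $\calM_e$ has genus at least $2$. By Lemma~\ref{L:center} and \eqref{E:w}, there is a cover for which $N$ is an $s$-group and $\Theta\le\eps$. This suffices, since $\Delta\ge1/d$. Up to exchanging $p$ and $q$, four cases remain.

\begin{enumerate}[(i)]
\item Let $d=3$ and $r\in\{3,6\}$. Take $\calM_3$. Then $N$ is the group of maps $\mu_3\to\mu_3$ modulo constants. The class of the identity map is central in $E$. It lies in no inertia group, because $I_0$ and $I_\infty$ meet $N$ trivially and the maps in $I_1$ are not injective. So $\Theta\le1$, while $\Delta\ge4/3$.

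\item Let $d=3$ and $r=2$, with $p$ and $q$ odd. Take $\calM_2$. Then $G=A_4$, and $Z_G(I_1)/I_1$ has order $2$, so $w_1=2$. Thus $\Theta\le5/2$, while $\Delta=8/3$.

\item Let $d=3$ and $r=2$, with $p$ even. Take $\Qbar(\vartheta,\sqrt{1-\zeta/\vartheta}:\zeta\in\mu_3)$, which has ramification indices $6,3,2$. The automorphism negating all three square roots is central, and lies in neither $I_\infty$ nor $I_1$. So $\Theta\le2$, while $\Delta=13/6$.

\item Let $d=4$ and $r=2$. Take $\Qbar(\vartheta,\sqrt{\vartheta^2-1},\sqrt{\vartheta^2+1})$, which has ramification indices $4,4,2$. Negating $\vartheta$ and negating both square roots generate a central subgroup $(\Z/2\Z)^2$. It meets the cyclic groups $I_0$ and $I_\infty$ in at most two elements. It meets $I_1$ trivially, since the generator of $I_1$ negates just one square root. So $\Theta\le5/4$, while $\Delta=11/8$.
\end{enumerate}

In every case, a generator of $I_1$ is a normal generator of $N$. Indeed, the quotient of $N$ by its normal closure is the group of a cover of the $\vartheta$-line branched at most over $0$ and $\infty$. The ramification indices divide the coprime integers $p/d$ and $q/d$, so this cover is trivial.

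\subsection*{Step 2: negligible equations}
Let $M$ be the product of the primes at which $\calK$ does not have good reduction. Discard the triples $(A,B,C)$ for which one of the following holds.
\begin{itemize}
\item The triple is not typical for the polynomial $MABC$.
\item The integer $C$ has no large prime factor, or $\ell^2\mid ABC$ for some large prime $\ell$.
\item No prime $\ell\nmid M$ divides $AB$ exactly once.
\item There is a primitive solution with $xyz=0$.
\end{itemize}
The first two conditions remove $O(H^3L^{-10})$ triples. The third leaves $O(H)$ possible values of $AB$, so it removes $H^{2+o(1)}$ triples. A primitive solution with $z=0$ forces $(A,B)=(jy^q,-jx^p)$ for some $j\in\Z$, and there are $O(HL)$ such pairs. The cases $x=0$ and $y=0$ are similar. So $O(H^3L^{-10})$ triples are discarded in all.

\subsection*{Step 3: local masses}
Fix $(A,B)$ occurring in a remaining triple. Let $\calC$ be the set of $C$ for which $(A,B,C)$ remains and is soluble. By Eisenstein's criterion, $f=BT^d+A$ is irreducible over $K$. Define $\nu$ as in Lemma~\ref{L:roots}, using the set of primes dividing $MAB$. Fix a root $\sqrt[d]{-A/B}$ of $f$.

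For $C\in\calC$, choose a primitive solution and put
\[
t=-\frac{Ax^p}{By^q},\qquad\text{so that}\qquad t-1=-\frac{Cz^r}{By^q}.
\]
Define $\xi_t$ using a place that sends $\vartheta$ to $\sqrt[d]{-A/B}\;x^{p/d}y^{-q/d}$. The induced map $\rho\colon\GG\to E/N$ does not depend on $C$ or on the solution. It is unramified at the primes not dividing $MAB$. It is surjective because $f$ is irreducible over $K$.

If $\ell\nmid MABC$, then $\ell$ divides at most one of $x,y,z$. So $\xi_t$ is unramified at $\ell$ by Lemma~\ref{L:local}(a).

Now let $\ell\nmid M$ divide $ABC$ exactly once. If $\ell\mid A$, then $\ell\nmid yz$: otherwise $\ell$ divides both $y$ and $z$, so $\ell^2\mid Ax^p$ and $\ell\mid x$. Hence $i_0(t)\equiv1\pmod p$, and $C/B$ is a $d_1$th power modulo $\ell$. Similarly, if $\ell\mid B$, then $i_\infty(t)\equiv1\pmod q$, and $C/A$ is a $d_2$th power modulo $\ell$. If $\ell\mid C$, then $i_1(t)\equiv1\pmod r$, and $\nu(\ell)>0$.

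In each of these three cases, let $J$ be the set given by Lemma~\ref{L:local}(b). Let $\Lambda_\ell$ be the set of lifts $\lambda$ of $\rho|_{\GG_\ell}$ with $(\lambda(\iota_\ell),\lambda(\phi_\ell))\in J$. It contains $\xi_t|_{\GG_\ell}$, and it depends only on $A$, $B$, and $\ell$. We claim that
\begin{equation}\label{E:mass}
\frac{\#\Lambda_\ell}{\#N}\le
\begin{cases}
1/w_0&\text{if }\ell\mid A,\\
1/w_\infty&\text{if }\ell\mid B,\\
\nu(\ell)/w_1&\text{if }\ell\mid C.
\end{cases}
\end{equation}

Recall that $G/N=\mu_d$. In the first two cases, $J$ is permuted by $(\tau',\sigma')\mapsto(\tau',\tau'\sigma')$, and $\tau'$ generates $G/N$. So in each orbit, at most a fraction $1/d$ of the pairs have a prescribed image of $\sigma'$ in $E/N$. Thus $\#\Lambda_\ell\le\#J/d\le\#N/w_b$.

In the third case, $\tau\in N$, so the $G$-equivariant map $J\to(E/N)^2$ has image a single orbit. Since $\sigma$ acts on $\mu_d$ as the $\ell$th power map, this orbit has $d/\gcd(d,\ell-1)=d/\nu(\ell)$ elements. Each fiber therefore has at most $\nu(\ell)\#N/w_1$ elements. This proves \eqref{E:mass}.

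\subsection*{Step 4: many large primes}
Let $k$ be as in Proposition~\ref{P:main}. Let $\calC_1$ be the set of $C\in\calC$ with at least $k$ large prime factors. Fix $C_0$ and blocks $X_1,\dots,X_k$, and consider the tuples with $C_0\ell_1\cdots\ell_k\in\calC_1$. We may suppose that there is one. Then the set $S$ of primes dividing $MABC_0$ is good. By Step~2, each tuple consists of distinct primes outside $S$.

If $v\mid M$ or $v^2\mid ABC_0$, let $\Lambda_v$ be the set of all lifts. There are $o(\log L)$ such $v$, and $\#\Lambda_v=O(1)$ for each. For the other $v\in S$, define $\Lambda_v$ as in Step~3. By Steps~1 and~3, the lifts $\xi_t$ satisfy (a)--(c) of Proposition~\ref{P:main}. So the proportion of tuples in question is at most
\[
L^{\eps+o(1)}\prod_{\ell\mid A}w_0^{-1}\prod_{\ell\mid B}w_\infty^{-1}\prod_{\ell\mid C_0}\bigl(\nu(\ell)/w_1+\eps\bigr).
\]
Lemmas \ref{L:blocks} and~\ref{L:roots}(a) give
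\[
\#\calC_1\le HL^{1/w_1-1+O(\eps)}\prod_{\ell\mid A}w_0^{-1}\prod_{\ell\mid B}w_\infty^{-1}.
\]
By \eqref{E:mean},
\begin{equation}\label{E:many}
\sum_{A,B}\#\calC_1\le H^3L^{\Theta-3+O(\eps)}.
\end{equation}

\subsection*{Step 5: few large primes}
Let $\calC_2=\calC-\calC_1$. Fix $C_0$ and a block $X$, and consider the $\ell\in X$ with $C_0\ell\in\calC_2$. Step~3 imposes a power residue condition on $\ell$ at each prime that divides $AB$ and divides $MABC_0$ exactly once. These conditions confine $\ell$ to one class in a quotient $U$ of $(\Z/AB\Z)^\times$. Here $U$ has exponent dividing $r$, and
\[
L^{-O(1)}\le1/\#U\le L^{o(1)}g_1(A)g_2(B).
\]
By orthogonality and Lemma~\ref{L:chebotarev}, the proportion of such $\ell$ is $O(1/\#U)$.

Let $g(\ell)=\eps$ for large primes, and $g(\ell)=1$ otherwise. Then $g(C_0)\ge\eps^k$. Lemma~\ref{L:blocks}, applied with a single block, gives $\#\calC_2\le HL^{-1+O(\eps)}g_1(A)g_2(B)$. By \eqref{E:mean},
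\begin{equation}\label{E:few}
\sum_{A,B}\#\calC_2\le H^3L^{\Delta-\delta(d)-3+O(\eps)}.
\end{equation}

By Step~2, \eqref{E:many}, and \eqref{E:few}, at most $H^3L^{\Delta-3-1/(2d)+O(\eps)}$ equations are soluble. Compare this with Proposition~\ref{P:lower}, and take $\eps$ small. \qed

\begin{remark}
If $p=q=r\ge4$, then \eqref{E:many} holds with $\Theta\le\eps$, and the roles of the coefficients can be permuted. By \eqref{E:mean}, at most $H^3L^{-3+O(\eps)}$ triples have fewer than $k$ large prime factors in each coordinate. So for every $\eps>0$, only $O(H^3/(\log H)^{3-\eps})$ of these Fermat curves have a rational point.
\end{remark}

\section{Primes dividing the discriminant}

In the proof of Theorem~\ref{T:super} the cover varies with $F$. We therefore need a bound for the local mass at its primes of bad reduction.

\begin{lemma}\label{L:disc}
Let $F$ be an integral binary form of degree at least $3$. Let $\calK$ be a cover branched only over the roots of $F$, with ramification index $e\ge2$ at each. Let $\ell$ be a prime with $\ell\nmid\#E$ and $\ell^2\nmid\disc F$. Let $t=(x:y)$ range over the points for which $x,y$ are integers not both divisible by $\ell$, and $F(x,y)$ is nonzero with $\ell$-adic valuation divisible by $e$. Then the homomorphisms $\xi_t|_{\GG_\ell}$, together with all their $G$-conjugates, number at most $\#G$.
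\end{lemma}

\begin{proof}
No such $t$ reduces to a multiple root of $F$ modulo $\ell$. Otherwise, after moving $t$ to $(0:1)$ by $\operatorname{GL}_2(\Z_\ell)$, we would have $\ell\mid a_{n-1}$ and $\ell^2\mid a_n$, and so $\ell^2\mid\disc F$.

Let $R$ be the strict henselization of $\Z_\ell$. Remove the multiple roots from the special fiber of $\PP^1_R$, and let $\calU$ be the $e$th root stack of what remains along $F=0$. Then $\calU$ is smooth over $R$ with connected special fiber. Every $t$ lifts to $\calU(R)$.

Let $R'=R[\ell^{1/\#E}]$. By Abhyankar's lemma and purity of the branch locus, the cover extends to an $E$-torsor over $\calU_{R'}$. It is a disjoint union of $G$-torsors indexed by the embeddings of $K$. Let $\mathcal Y$ be the special fiber of the one belonging to our fixed embedding.

The element $\iota_\ell$ acts on the $E$-torsor, and it acts trivially on the special fiber of $\calU_{R'}$. So it moves each geometric point of $\mathcal Y$ by an element of $E$, and this element is locally constant on $\mathcal Y$. Since $G$ permutes the components of $\mathcal Y$ transitively, these elements form one $G$-conjugacy class. Each $\xi_t(\iota_\ell)$ is one of them.

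Fix $\tau$ in this class. If a tame homomorphism sends $\iota_\ell$ to $\tau$ and $\phi_\ell$ to $\sigma$, then $\sigma\tau\sigma^{-1}=\tau^\ell$. The image of $\sigma$ in $E/G$ is prescribed, so there are at most $\#Z_G(\tau)$ choices for $\sigma$. The class has $\#G/\#Z_G(\tau)$ elements.
\end{proof}

\section{Proof of Theorem~\ref{T:super}}

By the quantitative form of Hilbert's irreducibility theorem \cite{Cohen}, all but $O(H^{n+1/2}L)$ of the forms have $a_0\ne0$ and Galois group $S_n$. We consider only these. Let $\delta$ be the proportion of elements of $S_n$ having a fixed point. Then $\delta\ge1/2$, and $\delta=2/3$ if $n=3$.

\subsection*{Step 1: the covers}
If $(n,m)\ne(3,6)$, then $m$ has a prime power divisor $e=s^j$ with $n(1-1/e)>2$. If $(n,m)=(3,6)$, put $e=s=2$. Let $b_1,\dots,b_n$ be the roots of $F(T,1)$, and let
\[
\calM=\Qbar\Bigl(T,\ \Bigl(\frac{T-b_i}{T-b_1}\Bigr)^{1/e}:2\le i\le n\Bigr).
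\]
In the first case $\calM$ has genus at least $2$. Let $\calM'$ be given by Lemma~\ref{L:center} with $W=e/\eps$, and put $w=1/\eps$. In the second case, put $\calM'=\calM$ and $w=2$; here $\Gal(\calM/\Qbar(T))=(\Z/2\Z)^2$. In both cases $G=\Gal(\calM'/\Qbar(T))$ is an $s$-group of bounded order.

A place above $\infty$ identifies $\Gal(\calM'/\Q(T))$ with $G\rtimes\GG$. Let $\calK$ be the fixed field of the kernel of $\GG\to\Aut G$. This cover has $w_b\ge w$ at every branch point. Its group $E$ has bounded order, so only finitely many pairs $(E,G)$ occur up to isomorphism. Let $M$ be a common multiple of the orders $\#E$.

If $\ell\nmid Ma_0\disc F$, then $\infty$ and the $b_i$ form a divisor that is \'etale over $\Z_\ell$. By Grothendieck's specialization theorem \cite[XIII]{SGA1}, every Galois cover of degree prime to $\ell$ of the geometric generic fiber of $\PP^1-\{b_i\}$ extends uniquely over the strict henselization of $\Z_\ell$. The fiber of the extension over the section $\infty$ is split. Hence $\calK$ has good reduction at $\ell$.

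We apply Proposition~\ref{P:main} with $N=G$ and with the natural surjection $\rho\colon\GG\to E/G$. The inertia groups generate $G$. They are all conjugate in $E$, because $F$ is irreducible. So a generator of any one of them is a normal generator.

\subsection*{Step 2: the soluble equations}
Discard the pairs $(F,c)$ that are not typical for $Mca_0\disc F$. Discard also those for which some large prime $\ell\mid c$ satisfies $\ell^2\mid ca_0\disc F$. For given $F$, this last condition removes $O(HL/P_0)$ values of $c$. So $O(H^{n+2}L^{-10})$ pairs are discarded.

Choose $k$ and $D$ that work in Proposition~\ref{P:main} for all the pairs $(E,G)$. Fix $F$ occurring in a remaining pair. Define $\nu$ as in Lemma~\ref{L:roots}, using $f=F(T,1)$ and the set of primes dividing $Ma_0\disc F$. By \eqref{E:mean}, at most $HL^{-1+O(\eps)}$ values of $c$ have fewer than $k$ large prime factors.

For each of the other remaining $c$ for which \eqref{E:super} is soluble, choose a primitive solution and put $t=(x:y)$. This is not a branch point, since $F$ is irreducible. If $\ell^2\nmid c$, then $\ell$ does not divide both $x$ and $y$. Moreover, $F(x,y)$ and $c$ have the same $\ell$-adic valuation modulo $m$. Therefore:
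\begin{itemize}
\item If $\ell\nmid Mca_0\disc F$, then $\xi_t$ is unramified at $\ell$, by Lemma~\ref{L:local}(a).
\item If $\ell$ divides $c$ exactly once and $\ell\nmid Ma_0\disc F$, then $\xi_t(\iota_\ell)$ is a normal generator. Also, $\xi_t|_{\GG_\ell}$ lies in a set $\Lambda_\ell$ with $\#\Lambda_\ell/\#G\le\nu(\ell)/w$. Both statements follow from Lemma~\ref{L:local}(b), applied to each root of $F$ in $\Z_\ell$.
\item If $\ell$ divides $a_0\disc F$ exactly once and $\ell\nmid Mc$, then $\xi_t|_{\GG_\ell}$ lies in a set $\Lambda_\ell$ with $\#\Lambda_\ell/\#G\le1$, by Lemma~\ref{L:disc}.
\end{itemize}
These sets are stable under $G$ and depend only on $F$ and $\ell$. At the $o(\log L)$ remaining primes, allow all lifts.

Given $c_0$ and $k$ blocks, apply Proposition~\ref{P:main} with $S$ the set of primes dividing $Mc_0a_0\disc F$. The proportion of tuples for which $c_0\ell_1\cdots\ell_k$ is one of our values of $c$ is at most $L^{\eps+o(1)}\prod_{\ell\mid c_0}(\nu(\ell)/w+\eps)$. Apply Lemmas \ref{L:blocks} and~\ref{L:roots}(a), and sum over $F$. The number of soluble equations is at most
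\begin{equation}\label{E:superupper}
H^{n+2}L^{1/w-1+O(\eps)}.
\end{equation}

\subsection*{Step 3: the locally soluble equations}
Suppose that $\ell\nmid mc$ and that $F$ has a simple root over $\overline{\F}_\ell$. Then one of the curves $cz^m=F(x,1)$ and $cz^m=F(1,y)$ is geometrically integral over $\F_\ell$. By the Weil bound and Hensel's lemma, \eqref{E:super} then has a primitive solution in $\Z_\ell$, provided that $\ell$ does not divide a suitable fixed multiple $M'$ of $m^3$.

Since $n\ge3$, the forms with no simple root have codimension at least $2$. By Ekedahl's sieve \cite{Ekedahl}, a positive proportion of the forms have $a_0>0$ and $a_0\equiv1\pmod{M'}$, and have a simple root over $\overline{\F}_\ell$ for every $\ell\nmid M'$. We may also require them to be typical for $M'a_0\disc F$.

For each such $F$, apply Lemma~\ref{L:roots}(b) with $u=1$ and $U=\prod_{\ell\mid M'}\Z_\ell^\times/\Z_\ell^{\times m}$. The resulting equations are locally soluble. Over $\R$ and for $\ell\mid M'$, there is a solution with $(x,y)=(1,0)$. For $\ell\mid c$, there is one with $y=1$ and $z=0$. The other primes were treated above.

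So $\gg H^{n+2}L^{\delta-1-\eps}$ equations are locally soluble. Since $\delta-1/w\ge1/6$, comparison with \eqref{E:superupper} proves the theorem. \qed

\begin{remark}
Suppose that $(n,m)\ne(3,6)$. Steps 1 and~2 use only the irreducibility of $F$, and they apply equally to a single form. Thus, for each irreducible $F$ and each $\eps>0$, equation \eqref{E:super} is soluble for only $O(H/(\log H)^{1-\eps})$ integers $c$ with $|c|\le H$.
\end{remark}

\end{document}
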